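# Minimizers of elliptic integrands need not be regular almost everywhere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct integral currents that minimize a smooth, even, constant-coefficient, uniformly elliptic integrand and whose singular sets have positive measure. The integrand can be arbitrarily $C^\infty$-close to area. The current is the unique minimizer with its boundary, and its singular set can carry an arbitrarily large fraction of its mass. Examples exist in every dimension $m\ge2$ and codimension $n\ge10$. For surfaces, the singular set can be a copy of any compact, nowhere dense planar set with connected complement.

## 1. Introduction

Let $\Phi$ be a norm on $\Lambda_m\mathbb R^{m+n}$, smooth away from $0$. For a compactly supported integral $m$-current $T$, put
$$\Phi(T)=\int\Phi(\vec T)\,d\|T\|.$$
We call $T$ *$\Phi$-minimizing* if $\Phi(T)\le\Phi(S)$ for every such current $S$ with $\partial S=\partial T$. If $\Phi-c|\cdot|$ is convex for some $c>0$, then $\Phi$ is uniformly elliptic in the sense of Almgren and Federer [11, 5.1.2].

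A point of $\operatorname{spt}T\setminus\operatorname{spt}\partial T$ is *regular* if $\operatorname{spt}T$ is an embedded $C^1$ submanifold near it. The remaining points of this set form $\operatorname{Sing}T$.

### Known results

- **General elliptic integrands.** Almgren [1] proved almost everywhere regularity in 1968 for minimizing surfaces counted *without multiplicity*. The recent survey [8] lists this as the best result in general codimension. For integral currents, the theory gives an open dense regular set [11, §5.3]; see also [4, 10, 21]. It does not cover points where sheets of lower multiplicity come together.
- **Codimension one.** Minimizing currents are regular almost everywhere [11, 5.3.19]. In fact $\mathcal H^{m-2}(\operatorname{Sing}T)=0$, by Schoen, Simon and Almgren [22].
- **Area.** Almgren [2] proved $\dim\operatorname{Sing}T\le m-2$, and Chang [5] proved that singular points are isolated when $m=2$. Recent preprints [18] give almost everywhere regularity, and the dimension bound $m-1$, for all stationary integral varifolds.
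- **Single-valued graphs.** Lipschitz stationary graphs are regular almost everywhere for integrands near area [9]. Minimizers of quasiconvex integrals, under standard assumptions, have singular sets of less than full dimension [7].
- **Examples.** Morgan [17] found a singular anisotropic minimizing cone in $\mathbb R^4$. Guerra and Tione [13] found a two-dimensional polyconvex minimizer with a point singularity. Liu [16] constructed area-minimizing currents, in smooth metrics, whose singular sets have any dimension in $[0,m-2]$.

These results leave a basic question: *is an integral current that minimizes a smooth elliptic integrand regular almost everywhere?* To my knowledge it has remained open since [1, 11]. I know of no earlier example with a singular set of dimension greater than $m-2$. We show that the answer is no.

### New results

Let $\mathbb D\subset\mathbb C$ be the open unit disc. For $m\ge2$ and $n\ge10$, use coordinates
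$$(z,s,z_0,\zeta,s')\in\mathbb C\times\mathbb R^{m-2}\times\mathbb C\times\mathbb C^4\times\mathbb R^{n-10}=\mathbb R^{m+n}.$$
For $E\subset\mathbb D$, put
$$\widehat E=\{(z,s,z^2/2,0,0):z\in E,\ s\in(0,1)^{m-2}\}.$$

**Theorem A.** *Let $m\ge2$, $n\ge10$, $r\ge2$ and $\varepsilon>0$. Let $K\subset\mathbb D$ be a nonempty compact set with empty interior and connected complement. There are a norm $\Phi$ on $\Lambda_m\mathbb R^{m+n}$ and an integral $m$-current $T$ such that:*

1. *$\Phi$ is smooth away from $0$, $\Phi-\frac12|\cdot|$ is convex, and $\|\Phi-1\|_{C^r}<\varepsilon$ on the unit sphere;*
2. *$T$ is the unique $\Phi$-minimizing integral current with boundary $\partial T$.*

*Moreover, either of the following can be arranged.*

**(a)** *$T$ is the sum of two smooth graphs, and $\operatorname{Sing}T=\widehat K$.*

**(b)** *The regular set is connected and has multiplicity one, and $\operatorname{Sing}T=\widehat K\cup\widehat Z$ with $Z$ countable. Near no singular point is $\operatorname{spt}T$ a finite union of $m$-dimensional $C^1$ submanifolds.*

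**Corollary B.** *In both cases $K$ can be chosen so that*
$$\|T\|(\operatorname{Sing}T)>(1-\varepsilon)\,\mathbf M(T).$$
*In particular $\mathcal H^m(\operatorname{Sing}T)>0$. Every number in $[m-2,m]$ also occurs as $\dim_{\mathcal H}\operatorname{Sing}T$.*

Thus the density of the regular set cannot be improved to full measure. The theorems of Almgren [2] and Chang [5] fail under arbitrarily small smooth perturbations of the area integrand. Since $\Phi$ is even, $T$ induces a stable $\Phi$-stationary integral varifold away from its boundary, so the anisotropic analogue of [18] also fails.

The analytic core is the following theorem. Matrices carry the operator norm throughout.

**Theorem C.** *Let $K\subset\mathbb D$ be a nonempty compact set with connected complement, and let $r\ge2$ and $\varepsilon>0$. In each of the cases below there are $\nu\in C_c^\infty(\mathbb D;\mathbb C^{4\times4})$ with $\|\nu\|_{C^r}<\varepsilon$ and a solution of*
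$$\bar\partial v=\nu\,\partial v \tag{1}$$
*of the stated kind.*

**(a)** *$v:\mathbb C\to\mathbb C^4$ is smooth, and its zero set is $K$.*

**(b)** *$\pm v$ is a two-valued $\mathbb C^4$-valued function on $\mathbb C$ with zero set $K\cup Z$, where $Z\subset\mathbb D\setminus K$ is countable and has set of accumulation points $\partial K$. Off $K\cup Z$ its local branches are smooth and solve (1). Near each $z_*\in Z$ it equals $\pm(z-z_*)^{3/2}h(z)$, with $h$ holomorphic and nowhere zero. Finally, $|v|+|\nabla v|\to0$ as $z\to K$.*

Smooth elliptic equations without unique continuation go back to Pliś [19] and Cohen; see [15, §13.6]. Bär [3] prescribed zero sets of first-order elliptic systems inside a plane of codimension two. Coffman and Pan [6] obtained an isolated zero of infinite order for a Beltrami system with continuous coefficients. We need a nowhere dense zero set of positive area, for a smooth system arbitrarily close to the Cauchy–Riemann system.

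### Method and credits

The plan comes from Liu [16]: take two smooth sheets that meet exactly on the zero set of a function vanishing to infinite order, then adjust the geometry so that one closed form calibrates both. Liu's sheets cross in at least two directions, which limits their intersection to dimension $m-2$.

Our sheets are tangent, and we adjust the integrand instead of the metric. The function separating the sheets must then solve an elliptic system. Theorem C shows that its zero set can still be prescribed.

Fitting an integrand to a calibration also appears in [17]. Our surfaces are curves for a nonlinear Cauchy–Riemann equation, of the kind introduced by Gromov [12]. From the Pliś–Cohen constructions we take two ideas: exploit a multiple characteristic root, and absorb cutoff errors by dividing by a dominant solution.

## 2. Raising the frequency of a solution

On the cylinder $(t,y)\in\mathbb R\times\mathbb R/2\pi\mathbb Z$, put
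$$w=e^{-t+iy},\qquad D=-i\partial_y,\qquad L=\partial_t+D.$$
Then $Lw^\xi=0$ for $\xi\in\mathbb Z$. A *solution triple* $(U,A,B)$ consists of a smooth, **nowhere zero**, $\mathbb C^4$-valued function $U$ and smooth matrix functions $A,B$ such that
$$LU=A\,DU+BU. \tag{2}$$
We index the components of $\mathbb C^4$, and its standard basis $e_l$, by $l=0,1,2,3$.

**Lemma 1 (absorbing errors).** *Let $U,R$ be smooth $\mathbb C^4$-valued functions with $U$ nowhere zero. Put $B=RU^*/|U|^2$, so that $BU=R$. Suppose that at some point*
$$|U|\ge\alpha/Q,\qquad |\nabla^lU|\le Q\alpha,\qquad|\nabla^lR|\le\eta\alpha\qquad(0\le l\le r),$$
*where $\alpha>0$ and $Q\ge1$. Then $|\nabla^lB|\le C_r\eta Q^{2r+1}$ at that point, for $l\le r$.*

*Proof.* The map $U\mapsto U^*/|U|^2$ is homogeneous of degree $-1$. The chain rule therefore gives $|\nabla^l(U^*/|U|^2)|\le C_lQ^{2l+1}/\alpha$. Now apply the Leibniz rule. ∎

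For $x>0$ define
$$f_x(\sigma)=\int_{\mathbb R}e^{i\sigma\tau}F_x(\tau)\,d\tau,\qquad F_x(\tau)=\exp\Big(-\frac{\tau^2}{2x}-\frac{i\tau^5}{5x^3}\Big).$$
The map $x\mapsto f_x$ is smooth with values in the Schwartz space. Since $\tau^4F_x=ix^3F_x'+ix^2\tau F_x$, we have
$$f_x^{(4)}=x^3\sigma f_x+x^2f_x'. \tag{3}$$
We will need the sums (Zak transforms)
$$S_l(x,\rho,\sigma,\theta)=\sum_{j\in\mathbb Z}f_x^{(l)}(\sigma-j\rho)e^{ij\theta}.$$

**Lemma 2.** *There are $\rho_0,c>0$ such that $|S_0|+|S_1|\ge c$ whenever $x\in[1,9]$, $\rho\in[\rho_0/2,\rho_0]$ and $\sigma,\theta\in\mathbb R$.*

*Proof.* Put $H=\pi/\rho$ and $\Lambda=\theta/\rho+2H\mathbb Z$. Poisson summation gives
$$S_l=2H\sum_{\tau\in\Lambda}(i\tau)^lF_x(\tau)e^{i\sigma\tau}.$$
Choose adjacent points $\tau_0,\tau_1\in\Lambda$ with $0$ in the closed interval between them and $|\tau_0|\le H$. Then $|\tau_1|\le2H$, and every other point of $\Lambda$ has modulus at least $2H$. We have
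$$S_1-i\tau_1S_0=2iH\sum_{\tau\in\Lambda}(\tau-\tau_1)F_x(\tau)e^{i\sigma\tau}.$$
In the last sum the term at $\tau_1$ vanishes, and the term at $\tau_0$ has modulus at least $2He^{-H^2/(2x)}$. For $H\ge1$, the other terms total at most $CHe^{-2H^2/x}$.

Hence $(S_0,S_1)\ne0$ for all sufficiently small $\rho$, uniformly in the other variables. Each $|S_l|$ is continuous, $\rho$-periodic in $\sigma$ and $2\pi$-periodic in $\theta$. Compactness gives the lower bound. ∎

A nonzero holomorphic function cannot decay at an increasing rate along the cylinder, by the three circles theorem. The next lemma shows that a small perturbation of $L$ allows the rate to double.

**Lemma 3 (doubling).** *For every sufficiently large integer $k$ and every $a\in\mathbb C^4\setminus\{0\}$, there is a solution triple such that:*

1. *$A,B$ have compact support in $\{0<t<10\}$, and $\|A\|_{C^r}+\|B\|_{C^r}\le C_rk^{-1/20}$ for every $r$;*
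2. *$U=w^{3k}a$ near $\{t\le0\}$, and $U=w^{6k}b$ near $\{t\ge10\}$ for a constant vector $b$;*
3. *$|U|+|\nabla U|\le Ck|a|$ for $t\ge0$, and $|U|\le|a|/2$ at $t=10$.*

*The constants are independent of $k$ and $a$.*

*Proof.* It suffices to construct the triple for one nonzero vector $a$, which may depend on $k$. Any other vector is reached by multiplying $U$ by a scalar and a constant unitary matrix, and conjugating $A$ and $B$. Put
$$\lambda=k^{1/20},\qquad \gamma(t)=e^{-kt^2/2}.$$

**Step 1: exact modes.** Define
$$A_0V=(\lambda^{-1}V_1,\ \lambda^{-1}V_2,\ \lambda^{-1}V_3,\ -\lambda^{-22}V_0),$$
$$B_0(t)V=(0,\ 0,\ 0,\ \lambda^{-2}tV_0+\lambda^{-5}V_1).$$
Fix $\eta\in C_c^\infty(0,10)$ with $\eta=1$ on $[1,9]$, and let $\mathcal L=L-\eta A_0D-\eta B_0$. The coefficients $\eta A_0$ and $\eta B_0$ have $C^r$ norm at most $C_r/\lambda$. A function $w^\xi V(t)$ is annihilated by $\mathcal L$ exactly when
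$$V'=\eta(\xi A_0+B_0)V. \tag{4}$$

For $\xi>0$ put $x=\xi/k$ and $\sigma=\lambda^{11}(t-x)$. On $[1,9]$, system (4) reads
$$V_l'=\lambda^{19}xV_{l+1}\quad(l=0,1,2),\qquad V_3'=\lambda^{-13}\sigma V_0+\lambda^{-5}V_1.$$
By (3), it is solved by $V_l=(\lambda^8x)^{-l}f_x^{(l)}(\sigma)$. So for each positive integer $\xi$, the function
$$W_\xi=e^{\xi^2/(2k)}w^\xi V=\gamma(t)\,e^{\sigma^2/(2\lambda^2)}e^{i\xi y}\Big((\lambda^8x)^{-l}f_x^{(l)}(\sigma)\Big)_{l=0}^3 \tag{5}$$
satisfies $\mathcal LW_\xi=0$ for $1\le t\le9$.

**Step 2: an approximate solution with Gaussian decay.** Let $d=\lfloor\rho_0\lambda^9\rfloor$ and $\rho=d/\lambda^9\in[\rho_0/2,\rho_0]$. The frequency $\xi=jd$ corresponds to
$$x_j=jd/k,\qquad \sigma_j=\lambda^{11}t-j\rho.$$
Fix $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. For $1\le t\le9$ set
$$P=\sum_j\chi(\sigma_j/\lambda)\,W_{jd}.$$
Only indices with $|\sigma_j|<2\lambda$ occur. For these, $x_j=t-\lambda^{-11}\sigma_j\in[\frac12,10]$ and $e^{\sigma_j^2/(2\lambda^2)}\le e^2$.

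For all $j\in\mathbb Z$ and $0\le l\le3$,
$$\Big|\chi(\sigma_j/\lambda)e^{\sigma_j^2/(2\lambda^2)}x_j^{-l}f_{x_j}^{(l)}(\sigma_j)-t^{-l}f_t^{(l)}(\sigma_j)\Big|\le\frac{C\lambda^{-2}}{1+\sigma_j^2},$$
where the first term is read as zero if the cutoff vanishes. For $|\sigma_j|\le\lambda$ this follows from the mean value theorem and the uniform Schwartz bounds. For $|\sigma_j|>\lambda$ both terms are $O(\sigma_j^{-4})$. Summing over $j$ gives
$$P_l=\gamma\,\lambda^{-8l}\big(t^{-l}S_l(t,\rho,\lambda^{11}t,yd)+O(\lambda^{-2})\big).$$
By Lemma 2, for large $k$,
$$c\lambda^{-8}\gamma\le|P|\le C\gamma,\qquad |P_3|\le C\lambda^{-16}|P|. \tag{6}$$

Since the modes are exact solutions,
$$\mathcal LP=\lambda^{10}\sum_j\chi'(\sigma_j/\lambda)W_{jd}.$$
Only terms with $|\sigma_j|\ge\lambda$ occur here, and there the Schwartz functions in (5) are smaller than any power of $1/k$. Each differentiation of (5), or of a cutoff, costs at most a factor $Ck$. Therefore, for all $l$ and $N$,
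$$|\nabla^lP|\le C_lk^l\gamma,\qquad|\nabla^l\mathcal LP|\le C_{l,N}k^{-N}\gamma. \tag{7}$$

**Step 3: entry and exit modes.** Solve (4) on all of $\mathbb R$ with $\xi=3k$ and $\xi=6k$. This gives single modes $X,Y$ with $\mathcal LX=\mathcal LY=0$, which we normalize by
$$X(2,y)=\gamma(2)e^{3iky}e_3,\qquad Y(8,y)=\gamma(8)e^{6iky}e_3.$$
The matrix in (4) has norm $O(k/\lambda)$. Hence $|X|$ and $|Y|$ are positive decreasing functions of $t$, and
$$\begin{aligned}\log(|X|/\gamma)&=k(t-2)\big(\tfrac{t-4}2+O(\lambda^{-1})\big),\\ \log(|Y|/\gamma)&=k(t-8)\big(\tfrac{t-4}2+O(\lambda^{-1})\big).\end{aligned} \tag{8}$$
Differentiating (4) gives $|\nabla^lX|\le C_lk^l|X|$, and likewise for $Y$.

Fix smooth cutoffs in $t$, with values in $[0,1]$, such that:

- $\chi_1=1$ for $t\le\frac52$ and $\chi_1=0$ for $t\ge3$;
- $\chi_2=1$ on $[\frac32,\frac{17}2]$ and $\chi_2$ is supported in $(1,9)$;
- $\chi_3=0$ for $t\le7$ and $\chi_3=1$ for $t\ge\frac{15}2$.

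Put
$$U=\chi_1X+\chi_2P+\chi_3Y,\qquad \alpha=\gamma+|X|\mathbf 1_{\{t\le3\}}+|Y|\mathbf 1_{\{t\ge7\}}.$$
We claim that
$$|U|\ge c\lambda^{-8}\alpha\qquad(1\le t\le9). \tag{9}$$
On $[3,7]$ this follows from (6) and (8). On $[1,3]$, put $h=\lambda^{1/2}/k$ and distinguish three cases.

- If $t\le2-h$, then $\chi_1=1$, and $|X|\ge e^{\sqrt\lambda/3}\gamma$ by (8). So $|U|\ge|X|/2$.
- If $t\ge2+h$, then $\chi_2=1$ and $|X|\le e^{-\sqrt\lambda/3}\gamma$. So $|U|\ge|P|/2$ by (6).
- If $|t-2|\le h$, then $U=X+P$. By (4), $X$ is a scalar multiple of $e_3+O(\lambda^{-1/2})$. By (6), $P$ is almost orthogonal to $e_3$. So $|U|\ge(|X|+|P|)/2$.

The same argument applies on $[7,9]$, with $Y$ dominant for $t\ge 8+h$. This proves (9). Outside $[1,9]$ the function $U$ equals $X$ or $Y$, so $U$ is nowhere zero.

**Step 4: removing the error.** The error
$$R=\mathcal LU=\chi_1'X+\chi_2'P+\chi_3'Y+\chi_2\mathcal LP$$
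is supported in $\{1\le t\le9\}$. By (8), each of the first three terms is $O(e^{-k/6}\alpha)$, and its derivatives lose only powers of $k$. Together with (7), this gives, for $1\le t\le9$,
$$|\nabla^lR|\le C_{l,N}k^{-N}\alpha,\qquad|\nabla^lU|\le C_lk^l\alpha.$$
By (9) and Lemma 1, the matrix $B_1=RU^*/|U|^2$ is $O(k^{-N})$ in $C^r$ for all $r$ and $N$. Thus $(U,\ \eta A_0,\ \eta B_0+B_1)$ is a solution triple with properties 1 and 2.

Finally, $|a|=|X(0,y)|\ge e^{3k}$ by (8). Also $|X|\le|a|$ for $t\ge0$, $|P|\le C$, and $|Y|\le1$ for $t\ge7$. These bounds and the derivative estimates give property 3. ∎

Iterating, we can reach arbitrarily high frequencies in a fixed strip with a fixed small perturbation.

**Lemma 4.** *Given $r\in\mathbb N$ and $\varepsilon,\delta>0$, there are an integer $k_*\ge1$ and a constant $M$ with the following property. For every $a\ne0$ and every integer $I\ge1$, there is a solution triple such that:*

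1. *$A,B$ have compact support in $\{0<t<\delta\}$ and $C^r$ norm at most $\varepsilon$;*
2. *$U=w^{k_*}a$ for $t\le0$, and $U=w^{\kappa}b$ for $t\ge\delta$, where $\kappa=2^Ik_*$ and $b$ is constant;*
3. *$|U|+|\nabla U|\le M|a|$ for $t\ge0$.*

*Proof.* Let $q=20(r+1)+1$. For positive integers $J,H$ to be chosen, put
$$N_i=2^{J+\lfloor i/q\rfloor},\qquad k_i=2^{H+i-\lfloor i/q\rfloor},\qquad t_0=0,\qquad t_{i+1}=t_i+10/N_i.$$
Choose $J$ so that $\sum_{i\ge0}10/N_i=20q\,2^{-J}<\delta$.

For $0\le i<I$, take the triple of Lemma 3 with $k=k_i$. Compose it with $(t,y)\mapsto(N_i(t-t_i),N_iy)$ and multiply its coefficient $B$ by $N_i$. The result is a solution triple that passes, within $[t_i,t_{i+1}]$, from frequency $3N_ik_i$ to frequency $6N_ik_i=3N_{i+1}k_{i+1}$.

Choose the initial vectors successively so that consecutive pieces agree near their common endpoint. Continue by pure modes at both ends. This gives property 2 with $k_*=3\cdot2^{J+H}$.

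Since $i-\lfloor i/q\rfloor\ge20(r+1)\lfloor i/q\rfloor$, the coefficients of the $i$th piece have $C^r$ norm at most
$$C_rN_i^{r+1}k_i^{-1/20}\le C_r2^{(r+1)J-H/20}.$$
For large $H$, Lemma 3 applies to every $k_i$ and this bound is at most $\varepsilon$.

Finally, $|U|\le2^{-i}|a|$ at $t=t_i$. So on the $i$th piece, and beyond it if it is the last,
$$|U|+|\nabla U|\le CN_ik_i2^{-i}|a|=C2^{J+H}|a|.\qquad∎$$

## 3. Proof of Theorem C

We first solve
$$\bar\partial u=\mu\,\partial u+\beta u \tag{10}$$
with small smooth coefficients, and then remove $\beta$. Fix a small $\varepsilon'>0$.

**Step 1: nested lemniscates.** Hilbert's lemniscate theorem [20, Theorem 5.5.8] gives the following. If $K$ is compact with connected complement and $O\supset K$ is bounded and open, there is a nonconstant polynomial $p$ with $K\subset\{|p|<1\}$ and $\{|p|\le1\}\subset O$. After multiplying $p$ by a constant near $1$, we may assume that $p'\ne0$ on $\{|p|=1\}$.

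Put $O_0=\mathbb C$. Inductively choose polynomials $p_j$ and numbers $\delta_j>0$ so that the sets
$$Q_j=\{|p_j|\le1\},\qquad O_j=\{|p_j|<e^{-5\delta_j}\}$$
satisfy
$$K\subset O_j\subset Q_j\subset O_{j-1}\cap\mathbb D\cap\{\operatorname{dist}(\cdot,K)<1/j\},$$
and so that $p_j'\ne0$ on the compact collar $\mathcal A_j=Q_j\setminus O_j$. The relation $p_j(z)=e^{-t+iy}$ maps $\mathcal A_j$ locally conformally into the cylinder, with $0\le t\le5\delta_j$.

**Step 2: branch points.** In case (a), put $g_j=1$ for all $j$.

In case (b), put $g_1=1$. For $j\ge2$, choose finitely many disjoint closed segments $[c_i,c_i']$ in the open set $O_{j-1}\setminus Q_j$, with endpoints $1/j$-dense in that set. Put
$$g_j(z)=\prod_i\big((z-c_i)(z-c_i')\big)^{3/2}.$$
We fix a branch that is holomorphic off the segments. It is nowhere zero near $Q_j$, and it changes sign across each segment. The pair $\pm g_j$ is therefore defined on all of $\mathbb C$, with locally bounded gradient.

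Let $Z$ be the set of all endpoints, for all $j$. It can accumulate only on $\partial K$. Conversely, consider a disc centred on $\partial K$. For large $j$ it meets both $Q_j$ and the complement of $O_{j-1}$. Being connected, it meets $O_{j-1}\setminus Q_j$. Hence $Z$ accumulates at every point of $\partial K$.

**Step 3: constants fixed in advance.** Let $(U,A,B)$ be a solution triple with $|A|\le1$, and pull it back to $\mathcal A_j$. In the complex coordinate $-t+iy$ we have $L=-2\bar\partial$ and $D=\partial-\bar\partial$. By the chain rule, $u=g_jU$ solves (10) with coefficients
$$\mu_j=\frac{\overline{\ell_j}}{\ell_j}(A-2)^{-1}A,\qquad \beta_j=\overline{\ell_j}\,(A-2)^{-1}B-\frac{g_j'}{g_j}\mu_j,\qquad\text{where }\ell_j=\frac{p_j'}{p_j}.$$

Apply Lemma 4 with $r+j$ derivatives and width $\delta_j$. Take its tolerance so small that
$$\|\mu_j\|_{C^{r+j}}+\|\beta_j\|_{C^{r+j}}\le2^{-j}\varepsilon' \tag{11}$$
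for every triple it provides. Call the resulting constants $k_j$ and $M_j$, and put $h_j=g_jp_j^{k_j}$.

These data are now fixed for every $j$. The function $h_{j+1}$ is holomorphic and nowhere zero near $\mathcal A_j$, because its zeros and segments lie in $O_j$.

**Step 4: gluing.** We choose nonzero vectors $a_j$ inductively, starting from $a_1=e_0$, and set
$$u=h_ja_j\quad\text{on }O_{j-1}\setminus Q_j.$$
On these sets the coefficients of (10) are zero.

Suppose $a_j$ has been chosen, and write $\delta=\delta_j$. Take $U$ from Lemma 4, with initial vector $a_j$ and a large final frequency $\kappa$. Then $U=p_j^\kappa b$ for $t\ge\delta$. Choose
$$a_{j+1}\perp b,\qquad|a_{j+1}|=e^{-3\kappa\delta}|b|.$$
Property 3 of Lemma 4, at $t=\delta$, gives
$$|a_{j+1}|\le M_je^{-2\kappa\delta}|a_j|. \tag{12}$$

Fix cutoffs $\psi_\pm(t)$, independent of $\kappa$. Let $\psi_+$ rise from $0$ to $1$ inside $(\delta,2\delta)$, and let $\psi_-$ fall from $1$ to $0$ inside $(4\delta,5\delta)$. On $\mathcal A_j$ put
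$$u=\psi_-\,g_jU+\psi_+\,h_{j+1}a_{j+1}.$$
This matches the adjacent definitions smoothly. For $t\le\delta$ it is nowhere zero and solves (10) with coefficients $\mu_j,\beta_j$.

For $\delta\le t\le5\delta$, put $\alpha=e^{-\kappa t}|b|+|a_{j+1}|$. The two summands of $u$ are orthogonal. The first term of $\alpha$ is the larger one when $t\le3\delta$, and there $\psi_-=1$. The second is the larger one when $t\ge3\delta$, and there $\psi_+=1$. Hence
$$|u|\ge c\alpha,\qquad|\nabla^lu|\le C_l\kappa^l\alpha,$$
with constants independent of $\kappa$. On this part of the collar $\mu_j=\beta_j=0$, and the error in (10) is
$$R=\bar\partial u=(\bar\partial\psi_-)\,g_jp_j^\kappa b+(\bar\partial\psi_+)\,h_{j+1}a_{j+1}.$$
By the location of the cutoffs, $|\nabla^lR|\le C_l\kappa^le^{-\kappa\delta}\alpha$. Lemma 1 shows that $\beta_j'=Ru^*/|u|^2$ satisfies
$$\|\beta_j'\|_{C^{r+j}}\le2^{-j}\varepsilon' \tag{13}$$
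once $\kappa$ is large. Thus $u$ solves (10) on $\mathcal A_j$ with coefficients $\mu_j$ and $\beta_j+\beta_j'$. Both are compactly supported in the interior of $\mathcal A_j$.

Property 3 of Lemma 4 also gives
$$|u|+|\nabla u|\le M_j'(|a_j|+|a_{j+1}|)\quad\text{on }\mathbb D\cap(O_{j-1}\setminus O_j),$$
where $M_j'$ depends only on the data fixed in Step 3. By (12), we may take $\kappa$ so large that, in addition to (13),
$$(M_j'+M_{j+1}')|a_{j+1}|\le2^{-j}.$$
This completes the induction, and ensures that $|u|+|\nabla u|\to0$ as $z\to K$.

Set $u=0$ on $K$. Integrating along a segment to a nearest point of $K$ gives
$$|u(z)|=o(\operatorname{dist}(z,K)). \tag{14}$$
By (11) and (13), the series $\mu=\sum\mu_j$ and $\beta=\sum(\beta_j+\beta_j')$ converge in every $C^l$. Their sums are supported in $Q_1\subset\mathbb D$ and have $C^{r+1}$ norm at most $2\varepsilon'$.

In case (a), $u$ is $C^1$ and its gradient vanishes on $K$, so (10) holds everywhere. The system is elliptic because $|\mu|<1$. Hence $u$ is smooth, and its zero set is $K$. In case (b), $\pm u$ has zero set $K\cup Z$, and its local branches solve (10) off that set.

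**Step 5: removing $\beta$.** Let $\mathcal C$ be the Cauchy transform, so that $\bar\partial\mathcal C\phi=\phi$. Consider matrix functions $\phi\in C^{r,1/2}(\mathbb C)$ supported in $\overline{\mathbb D}$. The Schauder estimate bounds $\mathcal C\phi$ in $C^{r+1,1/2}(2\mathbb D)$, and $\sup_{\mathbb C}|\mathcal C\phi|\le C\sup|\phi|$. For small $\varepsilon'$, a Neumann series in this space therefore solves
$$\phi=\mu\,\partial\mathcal C\phi+\beta\,\mathcal C\phi+\beta,\qquad\|\phi\|_{C^{r,1/2}}\le C\varepsilon'.$$

The matrix $G=\mathrm{Id}+\mathcal C\phi$ is invertible everywhere and satisfies $\bar\partial G=\mu\,\partial G+\beta G$. It is smooth by elliptic regularity. It is holomorphic near each point of $Z$, since $\mu$ and $\beta$ vanish there.

Put $v=G^{-1}u$ and $\nu=G^{-1}\mu G$. Substituting $u=Gv$ into (10) gives (1), and $\|\nu\|_{C^r}\le C\varepsilon'<\varepsilon$. The remaining assertions, and (14), pass from $u$ to $v$. ∎

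**Remark.** The hypothesis on $K$ in Theorem C(a) is necessary whenever $\sup|\nu|<1$. Suppose $O$ is a bounded component of $\mathbb C\setminus K$. Then $v\in W_0^{1,2}(O)$, so $\int_O|\partial v|^2=\int_O|\bar\partial v|^2$. Equation (1) forces $v=0$ in $O$, a contradiction.

## 4. Proof of Theorem A

Take $\nu$ and $v$ from the corresponding case of Theorem C, with $\|\nu\|_{C^r}\le\frac12$ as small as we need. We may multiply $v$ by a small positive constant without changing $\nu$. In particular, we assume $|\nabla v|\le1$ on $\mathbb D$.

Let $\mathcal N$ be the zero set of $v$, so that $\mathcal N=K$ or $K\cup Z$. It is a compact, nowhere dense subset of $\mathbb D$. Both $\mathbb C\setminus\mathcal N$ and $\mathbb D\setminus\mathcal N$ are connected, because $\mathbb C\setminus K$ is connected and $Z$ is closed and discrete in it. With $\nabla v=0$ on $\mathcal N$, the pair $\pm(v,\nabla v)$ is continuous on $\mathbb C$.

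### 4.1. The current

Put
$$\Sigma=\{(z,s,z_0,\zeta,s'):\ z_0=z^2/2,\ \zeta=\pm v(z),\ s'=0\}.$$
Let $T$ be the current of this two-valued graph over $\mathbb D\times(0,1)^{m-2}$. Both sheets are oriented by the base, and the multiplicity is two where they coincide. Thus $T$ is the product of a rectifiable $2$-current $T_0$ in $\mathbb C^6$ with a cube.

In case (a), $T$ is a sum of two smooth graphs, so it is integral.

In case (b), choose cutoffs $\theta_j$ that vanish near $K$, equal $1$ outside its $1/j$-neighbourhood, and satisfy $|\nabla\theta_j|\le Cj$. The graph current defined by $\pm\theta_jv$ has no boundary over $\mathbb D$. Indeed, locally it is either a sum of two smooth graphs or, near $z_*\in Z$, the smooth image of a disc with parameter $(z-z_*)^{1/2}$. By (14), $\pm\theta_jv\to\pm v$ uniformly together with first derivatives, so these currents converge to $T_0$. Hence $\partial T_0$ is just the smooth graph over $\partial\mathbb D$, and $T$ is integral.

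### 4.2. The singular set

Over $\mathbb D\setminus\mathcal N$ the two local sheets are smooth and disjoint. There $T$ is regular with multiplicity one.

Consider a point over $z_*\in\mathcal N$. Since $|v(z)|=o(|z-z_*|)$, the tangent cone of $\operatorname{spt}T$ there is a single plane, which projects isomorphically onto the $(z,s)$-plane. If the point were regular, this projection would be injective on $\operatorname{spt}T$ nearby. Then $v$ would vanish near $z_*$, contradicting that $\mathcal N$ is nowhere dense. Therefore
$$\operatorname{Sing}T=\widehat{\mathcal N}.$$

In case (b), the regular set is a double cover of the connected set $(\mathbb D\setminus\mathcal N)\times(0,1)^{m-2}$. A small loop around a point of $Z$ exchanges the sheets, so the cover is connected.

An $m$-dimensional $C^1$ submanifold contained in $\operatorname{spt}T$ and passing through a point of $\widehat Z$ would locally be a graph. It would give a continuous single-valued branch of $(z-z_*)^{3/2}$ near $z_*$, which is impossible. Since $\widehat Z$ is dense in $\operatorname{Sing}T$, the last assertion of (b) follows.

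### 4.3. The integrand

Let $\mathrm{Gr}\subset\Lambda_m\mathbb R^{m+n}$ be the manifold of unit simple $m$-vectors. Let $\omega$ be the Kähler form in the variables $(z,z_0,\zeta)$, and put
$$\varphi=\omega\wedge ds,\qquad ds=ds_1\wedge\dots\wedge ds_{m-2}.$$
By Wirtinger's inequality, $\varphi\le1$ on $\mathrm{Gr}$, with equality on the product of any complex line with $\mathbb R^{m-2}$ (see [14]).

The oriented graphs over the $(z,s)$-plane form a chart of $\mathrm{Gr}$. We use coordinates $(c,c',p,q,\ell)$ on it. Here
$$dz_0=c\,dz+c'\,d\bar z,\qquad d\zeta=p\,dz+q\,d\bar z$$
in the $z$-directions, and $\ell$ collects all remaining entries of the linear map. Then $\varphi=1$ wherever $c'$, $q$ and $\ell$ vanish.

Fix a smooth cutoff $\vartheta$, independent of $\nu$ and $v$, with compact support in the part of the chart where $\varphi>0$. We require $\vartheta=1$ near the compact set where $|c|\le1$ and all other coordinates vanish. Define a smooth map $\Psi:\mathrm{Gr}\to\mathrm{Gr}$ by
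$$\Psi(c,c',p,q,\ell)=(c,\ c',\ p,\ q-\vartheta\,\nu(c)p,\ \ell)$$
in the chart, and by the identity elsewhere. The function $b=\varphi-\varphi\circ\Psi$ is supported in $\{\varphi>0\}$ and satisfies $\|b\|_{C^r}\le C\|\nu\|_{C^r}$.

On $T$ we have $c=z$; this is the purpose of the coordinate $z_0=z^2/2$. The tangent planes of $T$ therefore lie in the compact set
$$\mathcal G=\{|c|\le1,\ c'=0,\ \ell=0,\ (p,q)=\pm(\partial v,\bar\partial v)(c)\}.$$
Scale $v$ so that $\vartheta=1$ on $\mathcal G$. Equation (1) then gives
$$\varphi\circ\Psi=1\quad\text{on }\mathcal G. \tag{15}$$

Every closed subset of a manifold is the zero set of a smooth nonnegative function. So we can choose a smooth, even, $C^r$-small function $e\ge0$ on $\mathrm{Gr}$ with zero set $\mathcal G\cup(-\mathcal G)$. Define
$$\Phi(\xi)=1+b(\xi)+b(-\xi)+e(\xi),\qquad\xi\in\mathrm{Gr}.$$
This function is even and as $C^r$-close to $1$ as we wish.

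Where $\varphi\le0$, we have $\Phi>\varphi$. Where $\varphi>0$, we have $b(-\xi)=0$, so
$$\Phi-\varphi=(1-\varphi\circ\Psi)+e,$$
a sum of nonnegative terms. Since $-\mathcal G\subset\{\varphi<0\}$, (15) gives
$$\Phi\ge\varphi\ \text{ on }\mathrm{Gr},\quad\text{with equality exactly on }\mathcal G. \tag{16}$$

Extend $\Phi-1$ evenly to the unit sphere of $\Lambda_m\mathbb R^{m+n}$, using a fixed tubular neighbourhood of $\mathrm{Gr}$ and a fixed cutoff. Then extend $\Phi$ one-homogeneously. At a unit vector, the Hessian of $\Phi-\frac12|\cdot|$ annihilates the radial direction. On the orthogonal complement it equals $\frac12\mathrm{Id}+O(\|\Phi-1\|_{C^2})$. So $\Phi-\frac12|\cdot|$ is convex when $\nu$ and $e$ are small, and $\Phi$ is a norm satisfying assertion 1 of Theorem A.

If $\partial S=\partial T$, then (16) and the exactness of $\varphi$ give
$$\Phi(S)\ge S(\varphi)=T(\varphi)=\Phi(T).$$
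Thus $T$ is $\Phi$-minimizing.

### 4.4. Uniqueness

Suppose $\partial S=\partial T$ and $\Phi(S)=\Phi(T)$. By (16), $\vec S\in\mathcal G$ almost everywhere. In particular,
$$J=\big(\tfrac i2\,dz\wedge d\bar z\wedge ds\big)(\vec S)>0.$$

Let $f:\mathbb R^{m+n}\to\mathbb C^N$ be a $C^1$ map that is independent of $s$ and vanishes on $\Sigma$. On the tangent planes of $S$, write $df=f_+\,dz+f_-\,d\bar z$. We use two consequences of Stokes' theorem, both valid for $C^1$ maps by mollification.

First, since $f=0$ on $\operatorname{spt}\partial S$,
$$0=S\Big(\tfrac i2\sum_\alpha df_\alpha\wedge d\bar f_\alpha\wedge ds\Big)=\int(|f_+|^2-|f_-|^2)\,J\,d\|S\|.$$
Second, if $f_\pm=0$ almost everywhere, then
$$0=\partial S\big(|f|^2\operatorname{Re}z\;d(\operatorname{Im}z)\wedge ds\big)=\int|f|^2J\,d\|S\|.$$
Together these give the following implication:
$$|f_-|^2\le\tfrac12|f_+|^2\ \text{ a.e.}\quad\Longrightarrow\quad f_\pm=0\ \text{ a.e., and }f=0\text{ on }\operatorname{spt}S. \tag{17}$$

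We apply (17) three times.

1. For $f=s'$ we have $f_\pm=0$. So $s'=0$ on $\operatorname{spt}S$.
2. For $f=z_0-z^2/2$ we have $f_+=c-z$ and $f_-=0$. So $z_0=z^2/2$ on $\operatorname{spt}S$, and $c=z$ almost everywhere. By the definition of $\mathcal G$, it follows that $d\zeta=\pm dv(z)$ on almost every tangent plane.
3. Take $f=\zeta\otimes\zeta-v(z)\otimes v(z)$, which is single-valued and $C^1$ in both cases. At a given point, choose the sign of $v$ so that $d\zeta=dv$. Then
$$df=dv\otimes(\zeta-v)+(\zeta-v)\otimes dv.$$
For $x,y\in\mathbb C^4$ we have $|x\otimes y+y\otimes x|^2=2|x|^2|y|^2+2|\langle x,y\rangle|^2$. Since $|\bar\partial v|\le\frac12|\partial v|$, this gives
$$|f_-|^2\le|\partial v|^2|\zeta-v|^2\le\tfrac12|f_+|^2.$$
So $\zeta\otimes\zeta=v\otimes v$, that is, $\zeta=\pm v$, on $\operatorname{spt}S$.

Hence $S-T$ is a compactly supported integral cycle in $\Sigma$. The constancy theorem [11, 4.1.31] says that an integral $m$-cycle carried by a connected oriented $m$-manifold has constant multiplicity on it.

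The manifold $\Sigma\cap\{\zeta\ne0\}$ is a covering space of the connected unbounded set $(\mathbb C\setminus\mathcal N)\times\mathbb R^{m-2}$. All its components are therefore unbounded, so $S-T$ vanishes on it. Thus $S-T$ is supported in the connected unbounded $m$-manifold $\{z_0=z^2/2,\ \zeta=0,\ s'=0\}$. A second application of the constancy theorem gives $S=T$. This proves Theorem A. ∎

### 4.5. Proof of Corollary B

Let $F\subset[-1,1]$ be a Cantor set, and put $K=(F\times F)\cap\{|z|\le1-\delta\}$. This set is compact and nowhere dense. Its complement is connected, because every point outside $F\times F$ lies on a horizontal or vertical line that misses $K$.

Taking $\delta$ small and the measure of $F$ close to $2$ makes the area of $\mathbb D\setminus K$ as small as we wish. Since $|\nabla v|\le1$, the regular part of $T$ has mass at most $C|\mathbb D\setminus K|$ with $C$ absolute, whereas $\mathbf M(T)\ge2\pi$. This proves the first assertion.

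For the second, take $K$ to be a product of Cantor sets with any prescribed dimension in $[0,2]$. Then $\dim_{\mathcal H}\operatorname{Sing}T=m-2+\dim_{\mathcal H}K$. ∎

## 5. Further remarks

**Unique continuation.** Section 4.3 does not use that $K$ has empty interior, and in case (a) each sheet is calibrated separately. Taking $K$ to be a closed disc gives two distinct, connected, smooth $\Phi$-minimizing graphs that agree on an open set. So unique continuation also fails for integrands arbitrarily close to area.

**Cases not covered.** The construction does not decide almost everywhere regularity in codimensions $2\le n\le9$, or for real-analytic integrands.
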